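\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem*{conjHRL}{Connes' rigidity conjecture for higher rank lattices, strong form}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{im}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
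\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Xb}{\overline X}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Connes' Rigidity for $\PGL_n$ in Positive Characteristic]
{Connes' Rigidity Conjecture for Lattices in $\PGL_n$\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a nonarchimedean local field of any characteristic and let $n\geq3$. We prove that every lattice $\Gamma<\PGL_n(k)$ is W$^*$-superrigid. More precisely, an isomorphism $L(\Lambda)\cong L(\Gamma)^t$, where $\Lambda$ is an arbitrary countable group, exists only for $t=1$, and it is given by a group isomorphism, a character and a unitary. This proves Connes' rigidity conjecture for the groups $\PSL_n(\F_q[T])$ and shows that their factors have trivial fundamental group. The characteristic zero case is due to OpenAI.
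\end{abstract}

\maketitle

\section{Introduction}

Connes discovered that the factor $L(\Gamma)$ of an ICC (infinite conjugacy classes) group with property~(T) has a countable fundamental group and a countable outer automorphism group \cite{Con80}. He conjectured that it determines $\Gamma$ \cite{Con82}. A group $\Gamma$ is now called \textbf{W$^*$-superrigid} if $L(\Lambda)\cong L(\Gamma)$ implies $\Lambda\cong\Gamma$ for every countable group $\Lambda$. Ioana--Popa--Vaes found the first such groups \cite{IPV13}, and Chifan--Ioana--Osin--Sun found the first with property~(T) \cite{CIOS23}.

Property~(T) alone turned out to be insufficient. Counterexamples were given independently by OpenAI \cite{OAI26a} and by Zhou \cite{Zho26}. They do not touch the groups that motivated the conjecture, namely lattices in higher rank simple groups. For these, Houdayer asked whether the factor remembers the ambient group \cite{Hou23}, and Popa's version of the conjecture \cite[Section~3]{Pop07} predicts much more.

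\begin{conjHRL}
Let $\Gamma$ be a lattice in an adjoint simple algebraic group of rank at least two over a local field, and let $\Lambda$ be a countable group. If $\theta:L(\Lambda)\to L(\Gamma)^t$ is an isomorphism, then $t=1$, and $\theta$ comes from a group isomorphism and a character, up to unitary conjugacy.
\end{conjHRL}

OpenAI recently proved this over local fields of characteristic zero, as part of a classification of finite index bimodules \cite{OAI26b,OAI26c}. Their theorem does not cover arithmetic groups over function fields. This is also where the counterexamples come from: the two groups of \cite{Zho26} are split extensions of $\SL_3(\F_2[T])$ by locally finite groups. We show that $\SL_3(\F_2[T])$ itself satisfies the conjecture, as does every lattice in $\PGL_n$, uniform or not.

\begin{letterthm}\label{thm:main}
Let $k$ be a nonarchimedean local field, let $n\geq3$, and let $\Gamma<\PGL_n(k)$ be a lattice. Let $\Lambda$ be a countable group, let $t>0$, and let $\theta:L(\Lambda)\to L(\Gamma)^t$ be a $*$-isomorphism. Then:
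\begin{enumerate}
\item $t=1$;
\item there are an isomorphism $\delta:\Lambda\to\Gamma$, a character $\chi:\Lambda\to\mathbb T$ and a unitary $w\in L(\Gamma)$ such that the canonical unitaries satisfy
$$
\theta(v_s)=\chi(s)\,w^*u_{\delta(s)}w\qquad(s\in\Lambda).
$$
\end{enumerate}
\end{letterthm}

\begin{lettercor}\label{cor:main}
Let $\Gamma$ be as in Theorem~\ref{thm:main}, for example $\Gamma=\PSL_n(\F_q[T])$. Then $\Gamma$ is W$^*$-superrigid, the fundamental group of $L(\Gamma)$ is trivial, and
$$
\Out(L(\Gamma))\cong\operatorname{Hom}(\Gamma,\mathbb T)\rtimes\Out(\Gamma).
$$
\end{lettercor}

Our proof uses the geometry of projective space, and we do not treat the other simple groups in positive characteristic.

\subsection*{Relation to earlier work.}

The overall plan is the one described in the introduction of \cite{OAI26b}. One takes several copies of the bimodule defined by $\theta$, with $\Lambda$ acting diagonally, and constructs operator-valued measures on a flag variety. One proves that they are projection-valued and that they commute, first on two copies and then on three. Slicing and weak mixing then recover the group. Section~\ref{sec:completion} follows that last step closely. The plan in turn draws on Furman's self-couplings \cite{Fur99}. The algebra in which we work is a von Neumann coupling in the sense of Ishan--Peterson--Ruth \cite{IPR24}, attached to the comultiplication used in \cite{IPV13}. Chifan--Flood--Suzuki use a related coupling for mapping class groups \cite{CFS26}.

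At finite places, \cite{OAI26b} combines fixed algebras of compact open subgroups with a logarithm argument. Logarithms are unavailable in characteristic $p$, where $\SL_m(k)$ is even isomorphic to its proper closed subgroup $\SL_m(k^p)$. Our replacement is Proposition~\ref{prop:commuting}: an ergodic action of $\PGL_m(k)$ that is integrable in a suitable sense, and commutes with a nontrivial action of $\SL_m(k)$, is the translation action on $L^\infty(\PGL_m(k))$. We also use compact open fixed algebras, but then turn to contraction groups \cite{Wil94,BW04}. Obtaining a homomorphism from a commuting action goes back to Margulis \cite{Mar91}; see also Bader--Furman \cite{BF20}. The part played in \cite{OAI26b} by ``ordered Fourier transfer'' is played here by a count of triangles in the building (Lemma~\ref{lem:count}). Lemma~\ref{lem:noinv} adapts Ozawa's proof of solidity \cite{Oza04}. No result of \cite{OAI26b,OAI26c} is assumed.

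\setcounter{tocdepth}{1}
\tableofcontents

\section{Construction of the coupling}\label{sec:coupling}

Fix $k,n,\Gamma,\Lambda,\theta$ as in Theorem~\ref{thm:main}. Let $\cO$ be the valuation ring of $k$, let $\varpi$ be a uniformizer, and put $q=|\varpi|^{-1}$. Write $\PP$ and $\PP^*$ for the spaces of lines and hyperplanes in $k^n$. Elements of $\PP$ are called points.

Let $G^+$ be the image of $\SL_n(k)$ in $\PGL_n(k)$, and set
$$
G=\Gamma G^+,\qquad \Gamma^+=\Gamma\cap G^+.
$$
The quotient $\PGL_n(k)/G^+$ is abelian and $\Gamma$ has property~(T), so $[G:G^+]<\infty$. By Borel density \cite[Section~II.4]{Mar91}, finite index subgroups of $\Gamma$ have trivial centralizer. Thus $L(\Gamma^+)'\cap L(\Gamma)=\C$, and both $\Gamma$ and $\Lambda$ are ICC.

For a finite-dimensional $k$-vector space $V$, let $X(V)$ be the set of homothety classes of $\cO$-lattices in $V$. The distance $d(x,y)$ is the least $R$ such that $L_x\supset L_y\supset\varpi^RL_x$ for suitable representatives. Let $o=[\cO^n]$ and $\cV=Go\subset X(k^n)$. Since $G$ is unimodular, every $G$-invariant kernel $\mu$ on $\cV\times\cV$ that is nonnegative or has summable rows satisfies the \textbf{mass transport} identity
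$$
\sum_{x\in\cV}\mu(o,x)=\sum_{x\in\cV}\mu(x,o).
$$

We use two standard theorems repeatedly. The \textbf{Howe--Moore theorem} \cite{HM79} says that, in a continuous unitary representation $\pi$ of $\SL_m(k)$, the operators $\pi(s)$ converge weakly to the projection onto the invariant vectors as $s\to\infty$. The \textbf{imprimitivity theorem} \cite[Section~X.4]{Tak03} says that a $G$-von Neumann algebra whose center contains an equivariant copy of $L^\infty(G/Q)$ is induced from a $Q$-von Neumann algebra, which we call its \textbf{fiber}. Invariant subalgebras containing $L^\infty(G/Q)$, and equivariant automorphisms fixing it, are likewise induced from the fiber.

The isomorphism $\theta$ gives a Hilbert space $\cH$ with normal representations $u$ of $L(\Gamma)$ and $r$ of $L(\Lambda)$ whose images are each other's commutants, and with $\dim_{L(\Gamma)}\cH=t$. When $t=1$, we have $\cH=L^2(L(\Gamma))$ and $r_s\xi=\xi\theta(v_s)^*$. For $i=1,2$, put
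$$
M_i=\{r_s^{\otimes(i+1)}:s\in\Lambda\}'\subset B(\cH^{\otimes(i+1)}).
$$
We number the tensor slots $0,\dots,i$. The group $\Gamma^{i+1}$ acts on $M_i$ by conjugation. Let $N_i$ be the subalgebra fixed by the copies of $\Gamma$ in slots $1,\dots,i$.

\begin{lemma}\label{lem:N}
The representation of $\Lambda\times\Gamma^i$ with commutant $N_i$ is contained in a finite multiple of the regular representation. In particular, $N_i$ is a $\mathrm{II}_1$ factor. Only the scalars in $N_i$ commute with $\Gamma^+$ in slot $0$.
\end{lemma}

\begin{proof}
Embed slot $0$ in a finite multiple of $\ell^2(\Lambda)$. The unitary $\delta_s\otimes\xi\mapsto\delta_s\otimes(r_s^{\otimes i})^*\xi$ commutes with $\Gamma^i$ and removes the action of $\Lambda$ from the other slots. This proves the first assertion.

An element of $N_i$ commuting with $\Gamma^+$ is a $\Lambda$-invariant element of the finite factor $u(\Gamma^+)'\mathbin{\bar\otimes}(r(\Lambda)'')^{\bar\otimes i}$. Since $\Lambda$ is ICC, its conjugation representation on $\ell^2(\Lambda^i\setminus\{e\})$ is weakly mixing. The element therefore lies in the first slot, and belongs to $u(\Gamma^+)'\cap u(\Gamma)''=\C$.
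\end{proof}

Let $\cM_i$ be the algebra induced from $M_i$ to $G^{i+1}$. Write $\sigma$ for the action of $G$ in slot $0$ and $\rho$ for the action of $G^i$ in the other slots. The fixed algebra $\cM_i^\rho$ is induced from $N_i$, so it has a faithful normal $\sigma$-invariant tracial state. Since $G^+$ is transitive on $G/\Gamma$, Lemma~\ref{lem:N} and the Howe--Moore theorem give
\begin{equation}\label{eq:ergodic}
(\cM_i^\rho)^{\sigma(S)}=\C\quad\text{for every closed noncompact subgroup }S<G^+.
\end{equation}

We mostly work with $\cM=\cM_1$ and $\cN=\cM^\rho$. Explicitly, $\cM$ consists of the bounded measurable maps $T:G\times G\to M_1$ with
$$
T(g\gamma,g'\gamma')=\Ad(u_\gamma^*\otimes u_{\gamma'}^*)T(g,g'),
$$
and $G\times G$ acts by left translation. Integrating the trace of the $\mathrm{II}_\infty$ factor $M_1$ gives an invariant faithful normal semifinite trace $\Tr$ on $\cM$. We let $\cM$ act on $L^2(\cM,\Tr)$. The two embeddings of $\cM$ in $\cM_2$ that keep slot $0$ are written $T\mapsto T^{01}$ and $T\mapsto T^{02}$.

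A \textbf{measurement} on a locally compact $G$-space $\cY$ is a countably additive map $F$ from its Borel sets to $\cM_+$ such that $F(\cY)\leq1$ and $\rho_g(F(E))=F(gE)$. It is \textbf{sharp} if it is projection-valued and $F(\cY)=1$. The action $\sigma$ permutes measurements. If $\cY$ is compact metrizable, so is the set of measurements, under weak convergence on continuous functions. A \textbf{position} is a measurement on $\cV$ of total mass $1$.

\begin{lemma}\label{lem:position}
There is a sharp position $Z$ with $\Tr Z(o)<\infty$. Normalize $\Tr Z(o)=1$. Then $\tau(b)=\Tr(bY(o))$ is a faithful normal $\sigma$-invariant tracial state on $\cN$ that does not depend on the position $Y$.

There is also a position $Y$ such that $Y^{01}$ and $Y^{02}$ are the marginals of a positive $\cM_2$-valued measure on $\cV\times\cV$.
\end{lemma}

\begin{proof}
Modules over $L(\Lambda\times\Gamma)$ are classified by their dimension. Hence $\cH\otimes\cH\cong\cH'\otimes\ell^2(\Gamma)$ for an $L(\Lambda)$-module $\cH'$ of finite dimension. This gives a projection $P\in M_1$ of finite trace whose translates under $1\otimes u_\gamma$ sum to $1$. Choose a Borel map $\beta:G\to\Gamma$ with $\beta(g\gamma)=\beta(g)\gamma$, and put
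\begin{equation}\label{eq:Z}
Z(x)(g,g')=\sum_{\gamma:\,g'\gamma o=x}\Ad(u_{\beta(g)}^*\otimes u_\gamma)(P).
\end{equation}
This is a sharp position, and $\Tr Z(o)<\infty$ because the stabilizer of $o$ is compact. For $b\in\cN_+$, mass transport for $\Tr(b^{1/2}Y(x)b^{1/2}Z(y))$ gives $\Tr(bY(o))=\Tr(bZ(o))$. Taking $Y=\sigma_gZ$ gives invariance. Mass transport for $\norm{Z(x)bZ(y)}_2^2$ gives $\tau(b^*b)=\tau(bb^*)$, and faithfulness follows from equivariance.

Since $\cH$ embeds in multiples of both regular representations, there are $e,e'\in B(\cH)_+$ with $\sum_sr_ser_s^*=1=\sum_\gamma u_\gamma e'u_\gamma^*$. Define $Y$ by \eqref{eq:Z}, with $\sum_s\Ad(r_s^{\otimes2})(e\otimes e')$ in place of $P$. The same formula in three slots, applied to $\sum_s\Ad(r_s^{\otimes3})(e\otimes e'\otimes e')$, gives the joint measure.
\end{proof}

Call $\xi\in L^2(\cM)$ \textbf{subtracial} if $\norm{b\xi}_2^2\leq\tau(b^*b)$ for all $b\in\cN$. These vectors form a convex $\sigma$-invariant set. It contains $Z(x)T$ for every contraction $T\in\cM$, so its scalar multiples are dense. Let $E^R$ denote the closed $R$-neighborhood of a set $E$.

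\begin{lemma}\label{lem:short}
Let $Y$ be a position and let $\varepsilon>0$. There is $R$ such that
$$
\norm{Y(E)^{1/2}\xi}_2\leq\norm{Z(E^R)\xi}_2+\varepsilon
$$
for all $E\subset\cV$ and all subtracial $\xi$. If $Y$ is sharp, there is also a contraction $J\in\cN$ with $|1-\tau(J)|\leq\varepsilon$ and $Z(x)JY(y)=0$ whenever $d(x,y)>R$.

Moreover, $\ip{(\sigma_gY(E)-Y(E))\xi}{\xi}\to0$ as $g\to1$, uniformly in $E$ and in subtracial $\xi$.
\end{lemma}

\begin{proof}
Consider bounded columns $v=(v_x)_{x\in\cV}$ over $\cM$ with $\rho_g(v_x)=v_{gx}$. Then $v^*v\in\cN$, and mass transport gives $\tau(v^*v)=\norm{v_o}_2^2$. Denote this number by $\norm v_2^2$. For subtracial $\xi$, we have $\norm{v\xi}\leq\norm v_2$.

Take $v_x=Y(x)^{1/2}$, so that $v^*1_Ev=Y(E)$. The last assertion follows from $\norm{\sigma_g(v)-v}_2\to0$.

For large $R_0$, the bounded column $v'_x=Z(\{x\}^{R_0})v_xZ(\{x\}^{R_0})$ satisfies $\norm{v-v'}_2<\varepsilon/2$. Put $\varphi(\lambda)=\min(1,\lambda^{-1/2})$. The column $v'\varphi(v'^*v')$ is a nearest contraction to $v'$ in $\norm{\cdot}_2$, so its distance from $v$ is less than $\varepsilon$. Approximating $\varphi$ by a polynomial gives a contraction $v''$ with $\norm{v-v''}_2\leq\varepsilon$ and $v''_x=v''_xZ(\{x\}^R)$ for some $R$. Then $1_Ev''=1_Ev''Z(E^R)$, which proves the inequality. If $Y$ is sharp, take $J=v''^*v$.
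\end{proof}

For $2\leq m\leq n$, let $S_m\cong\SL_m(k)$ be the lower right corner of $\SL_n(k)$. It acts through its image in $G^+$.

\begin{lemma}\label{lem:noinv}
\begin{enumerate}
\item No nonzero measurement on $\PP$ or $\PP^*$ is $\sigma(G^+)$-invariant.
\item No nonzero measurement on the space $B$ of full flags is $\sigma(S_2)$-invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
The two slots of $\cM$ play symmetric roles. Thus $\cM^\sigma$ has a faithful normal $\rho$-invariant state, and $\cM$ contains a $\sigma$-equivariant unital copy of $\ell^\infty(\cV)$. In (1), averaging over $G/G^+$ and applying this state would give a nonzero finite $G$-invariant measure on a projective space, which is impossible.

For (2), let $\Phi$ be such a measurement. By \eqref{eq:ergodic}, we may assume $\Phi(B)=1$. By Stinespring's theorem, there is a $*$-homomorphism $\pi:C(B)\to\cM^{\sigma(S_2)}\mathbin{\bar\otimes}B(\ell^2)$ whose $(1,1)$ entry is $\Phi$.

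For $x\in\cV$ and $b\in B$, let $z\mapsto\psi(x,z)(b)$ be the $\ell^2$-normalized indicator function of the vertices of $\cV$ that lie in the sector from $x$ to $b$, within distance $N$ of $x$. These functions are equivariant and locally constant in $b$. Two sectors toward $b$ share a subsector whose tip is at a distance controlled by the distance between their tips. Hence, for fixed $y$,
$$
\psi_y:=\sum_z\psi(o,z)\psi(y,z)\longrightarrow1\quad\text{uniformly on }B\text{ as }N\to\infty.
$$
Put $\eta=\sum_x\pi(\psi(x,o))(Z(x)\otimes e_1)\in L^2(\cM)\otimes\ell^2$. Given $s\in S_2$, apply Lemma~\ref{lem:short} to $Y=\sigma_sZ$. By mass transport,
\begin{align*}
\ip{\eta J}{\sigma_s\eta}
&=\sum_{x,y}\Tr\bigl(\Phi(\psi(x,o)\psi(y,o))Z(x)JY(y)\bigr)\\
&=\sum_{d(o,y)\leq R}\Tr\bigl(\Phi(\psi_y)Z(o)JY(y)\bigr)\longrightarrow\tau(J).
\end{align*}
The same computation with $s=1$ and $J=1$ gives $\norm\eta=1$. Thus $\eta J$ is close to $\sigma_s\eta$ when $\varepsilon$ is small and $N$ is large.

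Since $J$ is a contraction acting on the right, the positive functional on $\cM$ defined by $\eta J$ is dominated by the state $\omega_N$ defined by $\eta$. Its mass is nearly $1$, so it is close to $\omega_N$ in norm. It follows that $\norm{\omega_N\circ\sigma_s-\omega_N}\to0$ for every $s\in S_2$. Restriction to the $\sigma$-equivariant copy of $\ell^\infty(\cV)$ yields an $S_2$-invariant mean on $\cV$. This is impossible, since $S_2$ contains a discrete nonabelian free group, which acts freely on $\cV$.
\end{proof}

\section{Limits along a singular ray}

Recall the polyhedral compactification $\Xb$ of $X(k^n)$ \cite{Lan96,GR06}. A point of $\Xb$ is a flag $0=V_0<\dots<V_l=k^n$ together with an element of $X(V_i/V_{i-1})$ for each $i$. The quotients $V_i/V_{i-1}$ are its \textbf{blocks}.

If $x=g\diag(t_1,\dots,t_n)o$, where $g\in\PGL_n(\cO)$ and $|t_1|\geq\dots\geq|t_n|$, its \textbf{gaps} are
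$$
\alpha_i(x)=\log_q|t_i/t_{i+1}|\qquad(1\leq i<n).
$$
A sequence of such vertices converges if the elements $g$ converge and each gap is eventually constant or tends to infinity. The limit flag consists of the limits of the spaces $g\langle e_1,\dots,e_i\rangle$ for which $\alpha_i\to\infty$. The remaining gaps describe the lattices in the blocks, relative to those induced by $\cO^n$.

The gaps extend to continuous maps $\Xb\to\mathbb N\cup\{\infty\}$. A \textbf{stratum} is obtained by prescribing which gaps are infinite, or equivalently the dimensions of the blocks. It is a bundle over a flag variety, with countable discrete fibers. For a block $b$ of a stratum, let $\alpha_b$ be the sum of the gaps whose indices lie inside $b$. On the closure of the stratum, $\alpha_b$ is infinite exactly where $b$ has been subdivided.

Every point of $\Xb$ determines a probability measure on the full flags refining its flag: choose a flag in each block uniformly with respect to its lattice. By Lemma~\ref{lem:noinv}(2),
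\begin{equation}\label{eq:noinv}
\text{no nonzero measurement on $\Xb$ is $\sigma(S_2)$-invariant.}
\end{equation}

Extend $d$ to $\Xb$ by taking the maximum over the blocks when the two flags agree, and $\infty$ otherwise. The relation $\{d\leq R\}$ is closed, being the closure of the same relation on $X(k^n)$. For measurements on $\Xb$, write $F'\prec F$ if for every $\varepsilon>0$ there is $R$ such that
\begin{equation}\label{eq:prec}
\norm{F'(E)^{1/2}\xi}_2\leq\norm{F(E^R)^{1/2}\xi}_2+\varepsilon
\end{equation}
for all compact $E$ and all subtracial $\xi$. By Lemma~\ref{lem:short}, $Y\prec Z$ for every position $Y$.

\begin{lemma}\label{lem:prec}
Suppose $F'\prec F$.
\begin{enumerate}
\item If $\sigma_{g_j}F'\to F'_\infty$ and $\sigma_{g_j}F\to F_\infty$, then $F'_\infty\prec F_\infty$.
\item The relation persists after both measurements are restricted to a stratum.
\item If membership in a Borel set $E$ depends only on the flag, then $F'(E)\leq F(E)$.
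\end{enumerate}
\end{lemma}

\begin{proof}
The pairs $(\sigma_{g_j}F',\sigma_{g_j}F)$ satisfy \eqref{eq:prec} with the same constants. By the portmanteau theorem, the limits satisfy it with $E^R$ replaced by $O^R$, for any compact neighborhood $O$ of $E$. Letting $O$ decrease to $E$ proves (1). Assertions (2) and (3) follow from inner regularity, since points at finite distance have the same flag.
\end{proof}

In particular, if $\sigma_sF\prec F$ for all $s\in S_m$, then the flag marginal of $F$ is $\sigma(S_m)$-invariant.

\begin{lemma}\label{lem:HM}
Let $F$ be a measurement on a stratum $\cY$ whose flag marginal $\Phi$ is $\sigma(S_m)$-invariant. Let $E\subset\cY$ be compact open, or of the form $\{\alpha_b\leq R\}$ for a block $b$. Then $\sigma_sF(E)$ converges weakly as $s\to\infty$ in $S_m$. Consequently, the limit is $\sigma(S_m)$-invariant.
\end{lemma}

\begin{proof}
In the second case, forget the lattices in the blocks other than $b$. In both cases, $E$ is then compact open in a $G$-bundle with countable discrete fibers over a flag variety $\mathcal F$. Trivialize this bundle as $\mathcal F\times I$.

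Let $\Phi(f)=V^*\pi(f)V$ be the minimal Stinespring dilation of $\Phi$ on $L^2(\cM)$. The actions of $\rho(G)$ and $\sigma(S_m)$, and the right action of $\cM$, lift to the dilation. By the Radon--Nikodym theorem for completely positive maps, there are unique positive operators $T_i^s$ commuting with $\pi$ such that
$$
\sigma_sF(f\times\{i\})=V^*\pi(f)T_i^sV,\qquad\sum_{i\in I}T_i^s=1.
$$
They commute with the right action of $\cM$, and $T_i^s$ is the conjugate of $T_i^1$ by the lift of $\sigma_s$. Put
$$
c(s,s')=\sum_iV^*T_i^sT_i^{s'}V\in\cM.
$$
A change of trivialization only permutes the indices over Borel subsets of $\mathcal F$, so it does not change this sum. Hence $c(s,s')\in\cN$. Since $\sigma_g(c(s,s'))=c(gs,gs')$ for $g\in S_m$, the continuous kernel $\tau(c(s,s'))$ is left invariant.

This kernel is the Gram kernel of the vectors $(T_i^sVZ(o))_{i\in I}$. They therefore form an orbit of a continuous unitary representation of $S_m$, and they converge weakly by Howe--Moore. Thus $\sigma_sF(E)Z(o)$ converges weakly for every compact open $E\subset\mathcal F\times I$. By equivariance, the same holds with any $Z(x)$ in place of $Z(o)$. These projections sum to $1$, which proves the lemma.
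\end{proof}

Given a measurement $F$ on a stratum, call a block $b$ \textbf{$m$-tight} if
$$
\lim_{R\to\infty}\ \sup_{s\in S_m}\Tr\bigl(\sigma_sF(\{\alpha_b>R\})Z(o)\bigr)=0.
$$

\begin{lemma}\label{lem:rank}
Let $2\leq m\leq n$. Let $F$ be a nonzero measurement on a stratum $\cY$, with $\sigma_sF\prec F$ for all $s\in S_m$. Then $\cY$ has a block of dimension at least $m$ that is not $m$-tight.
\end{lemma}

\begin{proof}
Let $m=2$. Blocks of dimension one are tight. If all blocks were $2$-tight, a cluster point of $\sigma_sF$, as $s\to\infty$, would have nonzero restriction to $\cY$. This restriction is invariant by Lemma~\ref{lem:HM}, contradicting \eqref{eq:noinv}.

Let $m>2$. Choose $g_j\to\infty$ in $S_m$, commuting with $S_{m-1}$, such that $\sigma_{g_j}F$ converges to a measurement $F'$. Then $\tau(F'(\Xb))=\tau(F(\cY))>0$. Let $F''$ be a nonzero restriction of $F'$ to a stratum $\cY''$. By Lemma~\ref{lem:prec} and induction, $\cY''$ has a block $b''$ of dimension at least $m-1$ that is not $(m-1)$-tight for $F''$. It comes from a block $b$ of $\cY$.

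Suppose $b''=b$. By Lemma~\ref{lem:HM}, each $F'(\{\alpha_b\leq R\})$ is $\sigma(S_m)$-invariant. For $s\in S_{m-1}$, we obtain
$$
\sigma_sF''(\{\alpha_b>R\})\leq F'(\{R<\alpha_b<\infty\}).
$$
The right side decreases to zero, contrary to the choice of $b''$. Thus $b''$ is a proper part of $b$, and $b$ has dimension at least $m$. Moreover, $\tau(F'(\{\alpha_b=\infty\}))>0$, so $b$ is not $m$-tight for $F$.
\end{proof}

Set
$$
a=\diag(\varpi^{-n},1,\dots,1)\in G^+,\qquad Z_j=\sigma_{a^j}Z\quad(j\in\mathbb Z).
$$
Let $\cY_{\mathrm{pt}}$ and $\cY_{\mathrm{hyp}}$ be the strata with block dimensions $(1,n-1)$ and $(n-1,1)$. They lie over $\PP$ and $\PP^*$, respectively.

\begin{proposition}\label{prop:type}
Every cluster point of $Z_j$, as $|j|\to\infty$, is carried by $\cY_{\mathrm{pt}}\cup\cY_{\mathrm{hyp}}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:HM}, applied to $Z$ and the trivial flag, the restriction of a cluster point to $X(k^n)$ is $\sigma(S_n)$-invariant. It vanishes by \eqref{eq:noinv}. Since $a$ commutes with $S_{n-1}$, Lemma~\ref{lem:rank} applies with $m=n-1$ to every other nonzero restriction to a stratum.
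\end{proof}

\section{Sharpness of the boundary measurements}

For $x=g\diag(t_1,\dots,t_n)o$ as above, the \textbf{attracting point} $x^+=g\langle e_1\rangle$ is well defined up to distance $q^{-\alpha_1(x)}$. The attracting hyperplane is defined dually. For a clopen set $f\subset\PP$ and sufficiently large $\ell$, put
$$
E(f,\ell)=\{x\in\cV:\alpha_1(x)\geq\ell,\ x^+\in f\}.
$$
Also put
$$
W_C=\{x\in\cV:\alpha_i(x)\leq C\text{ for all }i\geq2\}.
$$

The next lemma uses $n\geq3$ in an essential way. Two segments from $o$ toward distinct points of $\PP$ form a bent path, and the endpoints of this path determine where it bends.

\begin{lemma}\label{lem:count}
Let $f,f'\subset\PP$ be disjoint clopen sets and let $C\geq0$. There is $C'$ such that, for all large $\ell$ and every nonnegative $G$-invariant kernel $\mu$,
$$
\sum_{\substack{x\in E(f,\ell)\cap W_C\\ y\in E(f',\ell)\cap W_C}}\mu(x,y)
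\leq C'\sum_{y:\ \alpha_1(y),\,\alpha_{n-1}(y)\geq\ell-C'}\mu(o,y).
$$
\end{lemma}

\begin{proof}
Given any $x,y\in\cV$, scale representatives so that the second largest elementary divisor of $L_y$ relative to $L_x$ has absolute value $1$. The class $c(x,y)=[L_x\cap L_y]$ depends equivariantly on $(x,y)$.

Now let $x,y$ occur on the left side, and let $v,v'$ be primitive vectors spanning $x^+,y^+$. Since $f$ and $f'$ are at positive distance, $v$ and $v'$ belong to a basis of a lattice $L_0$ at bounded distance from $o$. The vertices $x$ and $y$ are at bounded distance from
$$
[L_0+\lambda\cO v]\quad\text{and}\quad[L_0+\lambda'\cO v'],\qquad|\lambda|,|\lambda'|\geq q^\ell.
$$
These two lattices have relative elementary divisors $(\lambda',1,\dots,1,\lambda^{-1})$, and their intersection is $L_0$. Elementary divisors and intersections change by a bounded amount when the lattices do. Hence $d(o,c(x,y))\leq C_1$, and the first and last gaps of $y$ seen from $x$ are at least $\ell-C_1$. Here $C_1$ depends only on $f,f',C$.

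Let $\nu(z,x)$ be the sum of $\mu(x,y)$ over those $y$ that satisfy this gap condition and $d(z,c(x,y))\leq C_1$. The left side is at most $\sum_x\nu(o,x)=\sum_z\nu(z,o)$. In the last sum, each $\mu(o,y)$ is counted boundedly many times.
\end{proof}

Let $p_0=\langle e_1\rangle$ and $h_0=\langle e_2,\dots,e_n\rangle$. For a point or hyperplane $z$, let $Q_z$ be its stabilizer in $G$, and let $U_z$ be the unipotent radical of $Q_z$.

\begin{proposition}\label{prop:sharp}
After composing $\sigma$ with the transpose-inverse automorphism of $G$ if necessary, there are sharp measurements $\Phi_{p_0}$ on $\PP$ and $\Phi_{h_0}$ on $\PP^*$ with the following properties.
\begin{enumerate}
\item For every position $Y$, each cluster point of $\sigma_{a^j}Y$ as $j\to+\infty$ is $\sigma(U_{p_0})$-invariant, is carried by $\cY_{\mathrm{pt}}$, and has flag marginal $\Phi_{p_0}$.
\item The same holds as $j\to-\infty$, with $U_{h_0}$, $\cY_{\mathrm{hyp}}$ and $\Phi_{h_0}$.
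\item $\Phi_{p_0}$ is $\sigma(Q_{p_0})$-invariant, and $\Phi_{h_0}$ is $\sigma(Q_{h_0})$-invariant.
\end{enumerate}
\end{proposition}

\begin{proof}
If $g\in U_{p_0}$, then $a^{-j}ga^j\to1$ as $j\to+\infty$. The last assertion of Lemma~\ref{lem:short} therefore gives the invariance in (1), and similarly in (2).

The \emph{point part} of a cluster point of $Z_j$ is the image on $\PP$ of its restriction to $\cY_{\mathrm{pt}}$. Define the hyperplane part similarly. Let $\Phi$ and $\Phi'$ be two point parts, each coming from either end of $\mathbb Z$. We claim that
\begin{equation}\label{eq:orthogonal}
\Phi(f)\Phi'(f')=0\qquad\text{for disjoint clopen }f,f'\subset\PP.
\end{equation}
Apply Lemma~\ref{lem:count} to $\mu(x,y)=\Tr(Z_i(x)Z_j(y))$. It gives
\begin{multline*}
\norm{Z_i(E(f,\ell)\cap W_C)\,Z_j(E(f',\ell)\cap W_C)}_2^2\\
\leq C'\Tr\bigl(Z(o)Z_{j-i}(\{\alpha_1,\alpha_{n-1}\geq\ell-C'\})\bigr).
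\end{multline*}
By Proposition~\ref{prop:type} and compactness, the upper limit of the right side as $|j-i|\to\infty$ tends to zero as $\ell\to\infty$. Take weak limits first in $j$ and then in $i$, along the subsequences defining $\Phi'$ and $\Phi$. The limits of the two projections do not depend on $\ell$, so their product is zero. As $C\to\infty$, these limits increase to $\Phi(f)$ and $\Phi'(f')$. This proves \eqref{eq:orthogonal}.

The masses $c=\Phi(\PP)$ and $c'=\Phi'(\PP)$ are scalars by \eqref{eq:ergodic}. From \eqref{eq:orthogonal},
$$
c'\Phi(f)=\Phi(f)\Phi'(f)=c\Phi'(f).
$$
Thus all nonzero point parts are multiples of one sharp measurement. By duality, the same holds for hyperplane parts.

If nonzero point parts occurred at both ends, this sharp measurement would be invariant under $\langle U_{p_0},U_{h_0}\rangle=G^+$, contradicting Lemma~\ref{lem:noinv}(1). The transpose-inverse automorphism preserves $G$ and sends $a$ to $a^{-1}$. We may therefore assume that all point parts at $-\infty$ vanish.

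By mass transport, the gaps under the probability measure $\Tr(Z(o)Z_{-j}(\cdot))$ have the same law as those under $\Tr(Z(o)Z_j(\cdot))$, listed in reverse order. Hence all hyperplane parts at $+\infty$ vanish. This proves (1) and (2) for $Z$. Lemma~\ref{lem:prec} gives them for every position.

Finally, take $Y=\sigma_gZ$, where $g$ centralizes $a$. Both measurements are then seen to be $\sigma_g$-invariant, which proves (3).
\end{proof}

We keep this choice of $\sigma$ from now on, and define $\Phi_{gp_0}=\sigma_g\Phi_{p_0}$ and $\Phi_{gh_0}=\sigma_g\Phi_{h_0}$. Two distinct maximal parabolic subgroups generate a group containing $G^+$. By Lemma~\ref{lem:noinv}(1),
\begin{equation}\label{eq:distinct}
\Phi_p\neq\Phi_{p'}\quad(p\neq p'),\qquad\Phi_h\neq\Phi_{h'}\quad(h\neq h').
\end{equation}
Projections that converge weakly to a projection converge strongly. Thus, for $\xi\in L^2(\cM)$,
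\begin{equation}\label{eq:strong}
\lim_{j\to+\infty}Z_j(E(f,\ell))\xi=\Phi_{p_0}(f)\xi,\qquad
\lim_{C\to\infty}\limsup_{j\to+\infty}\norm{Z_j(\cV\setminus W_C)\xi}_2=0.
\end{equation}
The dual statements hold for $\Phi_{h_0}$ as $j\to-\infty$.

\section{Rigidity of commuting actions}

In this section, $m\geq2$, $L=\PGL_m(k)$ and $S=\SL_m(k)$. An element of $L$ is \textbf{regular} if its eigenvalues have distinct absolute values, and \textbf{elliptic} if they all have the same absolute value.

For an element $g$ of a group $N$, let $\operatorname{con}_N(g)=\{x\in N:g^jxg^{-j}\to1\}$. In $L$, this is the unipotent radical of the parabolic subgroup defined by the absolute values of the eigenvalues of $g$. We need two facts about a metrizable totally disconnected locally compact group $N$.
\begin{itemize}
\item If $H\lhd N$ is closed, then $\operatorname{con}_N(g)$ maps onto $\operatorname{con}_{N/H}(gH)$ \cite[Theorem~3.8]{BW04}.
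\item For each $g\in N$, there is a compact open subgroup $V=V_+V_-$, where $V_\pm=\bigcap_{j\geq0}g^{\pm j}Vg^{\mp j}$ \cite[Lemma~1]{Wil94}.
\end{itemize}

\begin{lemma}\label{lem:subquotient}
Let $N<L$ and $H\lhd N$ be closed subgroups. If there is a nontrivial continuous homomorphism $\iota:S\to N/H$, then $H$ is trivial.
\end{lemma}

\begin{proof}
The kernel of $\iota$ is central. Choose a diagonal element of $S$ whose contraction group is the upper unitriangular group, and lift its image to $g\in N$. By the first fact, both $U^\pm=\operatorname{con}_N(g^{\pm1})$ have nilpotency class at least $m-1$. The unipotent radical of a parabolic subgroup with $l$ blocks has class $l-1$. Therefore $g$ is regular.

In a suitable eigenbasis $e_1,\dots,e_m$ of $g$, the groups $U^+$ and $U^-$ are upper and lower unitriangular. Each entry $(i,i+1)$ is nonzero on some element of $U^+$, since otherwise $U^+$ would have class at most $m-2$. The same holds for the entries $(i+1,i)$ and $U^-$.

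Let $\mathbf N$ be the identity component of the Zariski closure of $N$ over an algebraic closure of $k$. The group $N\cap\mathbf N$ is open, normal and of finite index in $N$, so it contains $U^\pm$ and a power of $g$. A subspace invariant under that power is spanned by basis vectors. The preceding paragraph shows that $\mathbf N$ acts irreducibly, and hence is semisimple. If it were not almost simple, it would preserve a tensor decomposition with factors of dimensions $m_1,m_2\geq2$. Its unipotent subgroups would then have class at most $\max(m_1,m_2)-1<m-1$. Thus $\mathbf N$ is almost simple.

If $H$ is finite, it centralizes $\mathbf N$. It is then trivial by Schur's lemma, since $\mathbf N$ has no nontrivial characters. Suppose that $H$ is infinite. Then $H\cap\mathbf N$ is Zariski dense in $\mathbf N$. We will find a regular element in $H$.

Let $\xi^\pm$ be the two opposite standard flags. The identity component of the Zariski closure of $\langle g\rangle U^\pm$ is solvable and fixes only the flag $\xi^\pm$. A Borel subgroup of $\mathbf N$ containing it must fix a flag, and so fixes exactly $\xi^\pm$. Since Borel subgroups are conjugate, $\xi^+$ and $\xi^-$ lie in one $\mathbf N$-orbit. Therefore the two conditions
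$$
h\xi^+\text{ is opposite to }\xi^+,\qquad h\xi^-\text{ is opposite to }\xi^-
$$
define nonempty Zariski open subsets of $\mathbf N$. Choose $h\in H$ satisfying both. All its lower left and upper right corner minors are nonzero. On the $i$-th exterior power, $1\leq i<m$, suitable scalar multiples of $g^jhg^{-j}h$ converge to a rank one operator whose trace is the product of the two corner minors of size $i$. Hence $h_1=g^jhg^{-j}h\in H$ is regular for large $j$.

Apply the second fact to $h_1$, and work in an eigenbasis of $h_1$. If $v\in V_\pm$, the conjugates $h_1^{\mp j}vh_1^{\pm j}$, $j\geq0$, remain bounded. Thus $v$ is triangular, and these conjugates converge to its diagonal part. They all belong to the closed coset $vH$. It follows that every element of $V$ is congruent modulo $H$ to a diagonal element of $N$. So $N/H$ has an open abelian subgroup. This is impossible, because no open subgroup of $S$ is abelian modulo the center.
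\end{proof}

\begin{proposition}\label{prop:commuting}
Let $L$ and $S$ act continuously, with commuting actions, on a von Neumann algebra $\cE$ with separable predual. Assume that:
\begin{enumerate}
\item $\cE^L=\C$;
\item there is an $L$-equivariant map $F:X(k^m)\to\cE_+$ with $\sum_xF(x)=1$;
\item $S$ acts nontrivially.
\end{enumerate}
Then $\cE\cong L^\infty(L)$, with $L$ acting by left translation.
\end{proposition}

\begin{proof}
\emph{Step 1: for every compact open $K<L$, the algebra $\cE^K$ is a direct sum of type $\mathrm I$ factors.}
For $b\in\cE^K_+$, the sum $\varphi(b)=\sum_{gK\in L/K}g(b)$ is invariant, so it is a scalar in $[0,\infty]$. A nonzero projection $e\in\cE^K$ has $\varphi(e)\geq1$. Consequently, $e\cE^Ke$ is finite-dimensional whenever $\varphi(e)<\infty$. The sums of $F$ over finite $K$-invariant sets have finite weight and increase to $1$. Their spectral projections show that the projections of finite weight have supremum $1$.

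\emph{Step 2: $S$ acts nontrivially on the center $\mathcal Z(\cE)$.}
Suppose otherwise. The group $S$ permutes the minimal central projections of $\cE^K$, with open stabilizers. By Howe--Moore, a proper open subgroup of $S$ is compact.

Assume that one such projection $z$ has compact stabilizer. Choose open normal subgroups $K_i$ of $K$ decreasing to the identity. The algebras $\mathcal Z(\cE^{K_i})^K$ form a decreasing sequence of subalgebras of $\mathcal Z(\cE^K)$. Let $z_i$ be the atom of $\mathcal Z(\cE^{K_i})^K$ above $z$. Then $z_i\cE^{K_i}$ is a finite sum of type $\mathrm I$ factors, so its fixed algebra under the finite group $K/K_i$ has finite-dimensional center. Thus $z_i$ is a finite sum of atoms of $\mathcal Z(\cE^K)$, and its stabilizer is compact.

The projection $\sup_iz_i$ commutes with every $\cE^{K_i}$, so it is central in $\cE$ and is fixed by $S$. For every $s\in S$, we therefore have $s(z)\leq z_i$ for some $i$, which forces $s(z_i)=z_i$. This expresses $S$ as a union of compact subgroups, which is absurd.

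Hence $S$ fixes the center of each $\cE^K$. By Step~1, it acts on $\cE^K$ by inner automorphisms. The implementing unitaries are unique up to the center, so their commutators are canonical. Given $s_1,\dots,s_4\in S$ with implementing unitaries $w_1,\dots,w_4\in\cE^K$, put
$$
w^K=[[w_1,w_2],[w_3,w_4]].
$$
Let $K'\lhd K$ be open. Since $K$ commutes with $S$, it fixes the two canonical inner commutators formed in $\cE^{K'}$. They therefore belong to $\cE^K$, where they implement $[s_1,s_2]$ and $[s_3,s_4]$. It follows that $w^{K'}=w^K$.

Passing to intersections and normal cores shows that $w^K$ is independent of $K$. It is therefore $L$-invariant, and hence scalar. Thus $[[s_1,s_2],[s_3,s_4]]$ acts trivially on every $\cE^K$, and so on $\cE$. Since $S$ is perfect, this contradicts (3).

\emph{Step 3: conclusion.}
By Step~1, $\mathcal Z(\cE)^K$ is atomic. An ergodic action of a compact group on a measure space is essentially transitive. Thus some $K$-orbit in the spectrum of $\mathcal Z(\cE)$ has positive measure, and $\mathcal Z(\cE)=L^\infty(L/H)$ for a closed subgroup $H$. The commuting action of $S$ is given by a continuous homomorphism to $N_L(H)/H$, which is nontrivial by Step~2. Lemma~\ref{lem:subquotient} gives $H=\{1\}$. By imprimitivity, $\cE=L^\infty(L)\mathbin{\bar\otimes}\cE^L=L^\infty(L)$.
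\end{proof}

\section{Commutation of the boundary measurements}

From now on, $L=\PGL_{n-1}(k)$. Let $\Omega$ be the space of injective linear maps $k^{n-1}\to k^n$, modulo scalars. The group $G$ acts transitively on $\Omega$, the group $L$ acts on the right, and $\Omega/L=\PP^*$. Write $\PP^*=G/Q$ and $\Omega=G/Q^0$, so that $Q/Q^0=L$.

Fix a hyperplane $h$, and let $S$ be a conjugate of $S_{n-1}$ in a Levi factor of $Q_h$. The algebra
$$
\cB_h=\{T\in\cM^{\sigma(U_h)}:T\text{ commutes with }\Phi_h\}
$$
is $\rho$-invariant, and $\Phi_h$ embeds $L^\infty(G/Q)$ in its center. Let $\cE$ be the algebra of $Q^0$-fixed elements of its fiber, and let $\cA_h\subset\cB_h$ be the algebra induced from $\cE$. By construction, $\sigma_g(\cA_h)=\cA_{gh}$.

\begin{proposition}\label{prop:frames}
The algebra $\cA_h$ is generated by a sharp measurement $\Theta$ on $\Omega$ whose marginal on $\PP^*$ is $\Phi_h$. There is a continuous homomorphism $\iota:Q_h\to L$, nontrivial on $S$, such that
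$$
\sigma_g\Theta(E)=\Theta(\{\omega:\omega\iota(g)\in E\})\qquad(g\in Q_h).
$$
If $F$ is a $\sigma(U_h)$-invariant measurement on $\cY_{\mathrm{hyp}}$ with flag marginal $\Phi_h$, then the measurements $\sigma_sF$, $s\in S$, generate $\cA_h$.
\end{proposition}

\begin{proof}
Such an $F$ exists by Proposition~\ref{prop:sharp}. A projection in the range of a positive operator-valued measure of mass $1$ commutes with the whole range. Hence $F$ takes values in $\cB_h$. Since $\cY_{\mathrm{hyp}}=G\times_QX(k^{n-1})$, the measurement $F$ is induced from a $Q$-equivariant partition of unity indexed by $X(k^{n-1})$. Its values lie in $\cE$, because $Q^0$ acts trivially on that set.

The action of $L$ on $\cE$ is ergodic by \eqref{eq:ergodic}. The commuting action of $S$ does not fix $F$, by \eqref{eq:noinv}. Proposition~\ref{prop:commuting} gives $\cE=L^\infty(L)$, and therefore $\cA_h=L^\infty(\Omega)$. Automorphisms of $L^\infty(L)$ commuting with left translations are right translations, which gives $\iota$.

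Proposition~\ref{prop:commuting} also applies to the subalgebra of $\cE$ generated by the $S$-translates of $F$. An equivariant embedding of $L^\infty(L)$ in itself is onto, so this subalgebra is $\cE$.
\end{proof}

We next compare this algebra with the measurements obtained by moving toward a point.

\begin{proposition}\label{prop:points}
The algebra $\cA_h$ is generated by the measurements $\Phi_p$, where $p\subset h$.
\end{proposition}

\begin{proof}
By equivariance, we may take $h=\langle e_1,\dots,e_{n-1}\rangle$. Then $p_0\subset h$, and $a$ fixes both $h$ and $h_0$. We will construct a nonzero operator that intertwines $\Phi_{p_0}$ with a measurement in $\cA_h$ and also commutes with $\Phi_{p_0}$.

\emph{Step 1: local operators.}
Fix integers $N$ and $C_0$. Each $x\in\cV$ partitions $\PP^*$ into finitely many clopen \emph{discs}: two hyperplanes lie in the same disc if their intersections with $L_x$ agree modulo $\varpi^NL_x$. For a disc $D$ at $x$, put
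\begin{align*}
\Omega(x,D)&=\{\omega:\im\omega\notin D,\ d([\omega\cO^{n-1}],[L_x\cap\im\omega])\leq C_0\},\\
T(x,D)&=Z(x)\,\Phi_{h_0}(D)\,\Theta(\Omega(x,D)).
\end{align*}
We can choose $N$ and $C_0$ so that
$$
\kappa:=\sum_D\Tr\bigl(T(o,D)\Phi_{h_0}(D)\bigr)
=\sum_D\norm{\Theta(\Omega(o,D))\Phi_{h_0}(D)Z(o)}_2^2>0.
$$
Indeed, otherwise $\Phi_h(\PP^*\setminus D)\Phi_{h_0}(D)Z(o)=0$ for all discs, and hence for all clopen $D$. Equivariance would give $\Phi_h=\Phi_{h_0}$, contradicting \eqref{eq:distinct}.

\emph{Step 2: bounded overlap.}
Fix $C$, and let $W$ be the set of $x\in W_C$ with $\alpha_1(x)\geq\ell_0$, where $\ell_0$ is large in terms of $N$ and $C$. For $x\in W$, let $D_x$ be the disc at $x$ containing the attracting hyperplane of $o$ seen from $x$. Put $\Omega_x=\Omega(x,D_x)$. All bounds in this step depend only on $N,C_0,C$.

In a suitable basis $b_1,\dots,b_n$ of $\cO^n$, the vertex $x$ is at bounded distance from $[\cO^n+\lambda\cO b_1]$, where $|\lambda|=q^{\alpha_1(x)}$ and $x^+=\langle b_1\rangle$. The disc $D_x$ contains $\langle b_2,\dots,b_n\rangle$. Let $\omega\in\Omega_x$, and let $V=\im\omega$ be the kernel of a linear form $\phi$. The condition $V\notin D_x$ gives
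$$
|\lambda\phi(b_1)|\leq C_1\max_{i\geq2}|\phi(b_i)|.
$$
Hence $V$ contains a vector $v=b_1+O(|\lambda|^{-1})$. It follows that $x$ and $[\omega\cO^{n-1}]$ are at bounded distance from
$$
[\cO^n+\lambda\cO v]\quad\text{and}\quad[(\cO^n\cap V)+\lambda\cO v],
$$
respectively. In particular, $x$ is at bounded distance from the sum of $\cO^n$ and the smallest multiple of $\omega\cO^{n-1}$ containing $\cO^n\cap V$. Thus each $\omega$ belongs to boundedly many sets $\Omega_x$.

Let $\Omega(f,\ell)$ be the set of $\omega$ such that $\omega\cO^{n-1}$, relative to $\cO^n\cap\im\omega$, has first gap at least $\ell$ and attracting point in $f$. The same description gives a constant $C_2$ such that, for clopen $f\subset\PP$ and large $\ell$,
\begin{equation}\label{eq:shadow}
\Omega_x\subset\Omega(f,\ell-C_2)\qquad(x\in W\cap E(f,\ell)).
\end{equation}

\emph{Step 3: a nonzero limit.}
For $j\geq0$, define
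$$
A_j=\sum_{x\in W}\sigma_{a^j}(T(x,D_x)).
$$
The summands have orthogonal ranges, so $A_j^*A_j\leq\sum_{x\in W}\sigma_{a^j}\Theta(\Omega_x)$. By Step~2, the operators $A_j$ are uniformly bounded. Mass transport gives
$$
\Tr(A_jZ(o))=\sum_{x\in W}\Tr\bigl(T(x,D_x)Z_{-j}(o)\bigr)
=\sum_D\Tr\bigl(T(o,D)Z_{-j}(E_D)\bigr).
$$
Here $E_D$ consists of the vertices whose last gap is at least $\ell_0$, whose other gaps are at most $C$, and whose attracting hyperplane lies in $D$. The sums converge absolutely by Cauchy--Schwarz.

By the dual form of \eqref{eq:strong}, we may choose $C$ so that the last expression is within $\kappa/2$ of $\kappa$ for all large $j$. Let $A\neq0$ be a weak cluster point of $(A_j)$.

\emph{Step 4: $A$ is an intertwiner.}
By \eqref{eq:shadow},
\begin{equation}\label{eq:intertwine}
Z_j(E(f,\ell))A_j=Z_j(E(f,\ell))A_j\,\sigma_{a^j}\Theta(\Omega(f,\ell-C_2)).
\end{equation}
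Over $k$, the absolute values of the elementary divisors of the powers of a matrix agree with those of their eigenvalues up to a bounded factor. Suppose that $\iota(a)$ does not have a simple dominant eigenvalue. Then the first gap of $\omega\iota(a)^j$ is bounded in $j$ for each $\omega$. The last projection in \eqref{eq:intertwine} therefore tends strongly to zero as $\ell\to\infty$, uniformly in $j$. Taking $f=\PP$ gives $A=0$, a contradiction.

Thus $\iota(a)$ has an attracting line $z_0\subset k^{n-1}$. Let $\Psi$ be the image of $\Theta$ under $\omega\mapsto\omega z_0$. It is a sharp $\sigma_a$-invariant measurement on $\PP$ with values in $\cA_h$. The last projection in \eqref{eq:intertwine} converges strongly to $\Psi(f)$ as $j\to\infty$. By \eqref{eq:strong}, we obtain $\Phi_{p_0}(f)A=\Phi_{p_0}(f)A\Psi(f)$. Applying this also to the complement of $f$ gives
\begin{equation}\label{eq:A1}
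\Phi_{p_0}(f)A=A\Psi(f).
\end{equation}

\emph{Step 5: $A$ commutes with $\Phi_{p_0}$.}
The invariant kernel $\mu(x,y)=\sum_D\norm{T(x,D)Z(y)}_2^2$ has summable rows and dominates $\norm{Z_j(x)A_jZ_j(y)}_2^2$ for every $j$. Let $f,f'$ be disjoint clopen sets and fix $C_3$. By Lemma~\ref{lem:count},
$$
\lim_{\ell\to\infty}\sup_j\ \norm{Z_j(E(f,\ell)\cap W_{C_3})\,A_j\,Z_j(E(f',\ell)\cap W_{C_3})}_2=0.
$$
The operators $A_j$ are uniformly bounded and $C_3$ is arbitrary. Hence \eqref{eq:strong} gives $\Phi_{p_0}(f)A\Phi_{p_0}(f')=0$, so $A$ commutes with $\Phi_{p_0}$.

\emph{Step 6: conclusion.}
By \eqref{eq:A1} and Step~5, $A(\Psi(f)-\Phi_{p_0}(f))=0$ for all clopen $f$. The projection onto the closed span of the ranges of these differences lies in $\cN$ and is $\sigma_a$-invariant. It is not $1$, since $A\neq0$. By \eqref{eq:ergodic}, it is zero. Thus $\Phi_{p_0}=\Psi$.

For $s\in S$, the measurement $\Phi_{sp_0}$ is now the image of $\Theta$ under $\omega\mapsto\omega\iota(s)z_0$. The pointwise stabilizer of $\iota(S)z_0$ in $L$ is normalized by $\iota(S)$. It does not contain $\iota(S)$, by \eqref{eq:distinct}, so it is trivial by Lemma~\ref{lem:subquotient}. In particular, this orbit spans $k^{n-1}$. The continuous maps $\omega\mapsto\omega\iota(s)z_0$ therefore separate the points of $\Omega$, and they generate $L^\infty(\Omega)$.
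\end{proof}

\begin{lemma}\label{lem:three}
The subalgebras $\cA_h^{01}$ and $\cA_h^{02}$ of $\cM_2$ commute.
\end{lemma}

\begin{proof}
We may take $h=h_0$. Apply $\sigma_{a^{-j}}$ to the joint measure of Lemma~\ref{lem:position}, and take a cluster point on $\Xb\times\Xb$. Its marginals are $F^{01}$ and $F^{02}$, where $F$ is as in Proposition~\ref{prop:frames}. Since $\Phi_h^{02}$ is a projection-valued marginal, it commutes with $F^{01}$. Applying $\sigma(S)$ shows that it commutes with $\cA_h^{01}$. Symmetrically, $\Phi_h^{01}$ commutes with $\cA_h^{02}$.

Both algebras therefore lie in the commutant of $\Phi_h^{01}$ and $\Phi_h^{02}$ in $\cM_2^{\sigma(U_h)}$. This commutant is induced from $Q\times Q$. Let $\widetilde\cE$ be the algebra of $(Q^0\times Q^0)$-fixed elements of its fiber. By \eqref{eq:ergodic}, $L\times L$ acts ergodically on $\widetilde\cE$. The two algebras give copies $\cE_1,\cE_2\subset\widetilde\cE$ of $L^\infty(L)$, each fixed by the other copy of $L$. Proposition~\ref{prop:commuting} applies to $\widetilde\cE^{L\times1}$, so $\widetilde\cE^{L\times1}=\cE_2$.

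For a compact open $K<L$, let $e_{gK}\in\cE_1$ be the indicator function of $gK$. The map
$$
P_K(b)=\sum_{gK\in L/K}e_{gK}\,b\,e_{gK}
$$
is a normal conditional expectation commuting with $L\times L$. Thus it preserves $\cE_2$, and $P_K(\cE_2)$ is the algebra of elements of $\cE_2$ commuting with all $e_{gK}$. Being translation invariant, this algebra equals $L^\infty(L/H_K)$ for a closed subgroup $H_K$. It contains an equivariant partition of unity indexed by $X(k^{n-1})$, namely the image under $P_K$ of one in $\cE_2$. So $H_K$ preserves a probability measure on $X(k^{n-1})$ and is compact.

The groups $H_K$ increase as $K$ decreases. The closure $H$ of their union is therefore a group of elliptic elements. The action of $s\in S$ carries the partition for $K$ to the partition for $\iota(s)K\iota(s)^{-1}$, so $\iota(S)$ normalizes $H$. The group $\iota(S)$ contains an element with nontrivial contraction group, which cannot lie in $H$. Lemma~\ref{lem:subquotient} gives $H=\{1\}$. Hence every $P_K$ fixes $\cE_2$, and $\cE_1$ commutes with $\cE_2$.
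\end{proof}

\begin{proposition}\label{prop:abelian}
There is a $(\Gamma\times\Gamma)$-invariant abelian von Neumann subalgebra $\cC_0\subset M_1$ such that:
\begin{enumerate}
\item $\cC_0^{01}$ and $\cC_0^{02}$ commute in $M_2$;
\item $\cC_0$ contains a projection $e$ with $\sum_{\gamma\in\Gamma}\Ad(1\otimes u_\gamma)(e)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cC\subset\cM$ be generated by all $\Phi_p$, $p\in\PP$, and by the center $L^\infty(G/\Gamma\times G/\Gamma)$. Since $n\geq3$, any two points lie in a hyperplane. By Propositions~\ref{prop:frames} and~\ref{prop:points}, $\cC$ is abelian and contains every $\cA_h$. By Lemma~\ref{lem:three}, $\cC^{01}$ commutes with $\cC^{02}$. The algebra $\cC$ is $(G\times G)$-invariant, so it is induced from a subalgebra $\cC_0\subset M_1$, which satisfies (1).

Take $h=\langle e_1,\dots,e_{n-1}\rangle$. The commuting algebras $\cA_h$ and $\cA_{h_0}$ give a sharp measurement on $\Omega\times\Omega$ with values in $\cC$. Its value on $\{\im\omega=\im\omega'\}$ is a $\sigma_a$-invariant projection in $\cN$. It vanishes by \eqref{eq:ergodic} and \eqref{eq:distinct}.

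Two distinct hyperplanes span $k^n$ and intersect nontrivially. Hence a projective transformation is determined, continuously, by its restrictions to them. So $G$ acts freely and properly on
$$
\Omega^{(2)}=\{(\omega,\omega'):\im\omega\neq\im\omega'\}.
$$
We have obtained a $\rho$-equivariant map from the spectrum of $\cC$ to $\Omega^{(2)}$. Fixing a generic coordinate in the first copy of $G$ gives a map from the spectrum of $\cC_0$ to $\Omega^{(2)}$ that is equivariant for $\Gamma$ in slot $1$. Pulling back a Borel fundamental domain proves (2).
\end{proof}

\section{Completion of the proof}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cA\subset B(\cH)$ be generated by the slices $(\mathrm{id}\otimes\varphi)(c)$, where $c\in\cC_0$ and $\varphi\in B(\cH)_*$. It is abelian by Proposition~\ref{prop:abelian}(1), and it is normalized by $u(\Gamma)$ and $r(\Lambda)$. Write $\cA=L^\infty(\Sigma)$. Then
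$$
\cC_0\subset\cA\mathbin{\bar\otimes}B(\cH)=L^\infty(\Sigma,B(\cH)).
$$

Evaluating a countable generating set of $\cC_0$ gives a measurable field of abelian algebras $\cC_0(y)\subset B(\cH)$, which is independent of the generating set almost everywhere. For almost every $y$, this algebra is normalized by $u(\Gamma)$, and
$$
\cC_0(\gamma y)=\cC_0(y),\qquad\cC_0(sy)=r_s\cC_0(y)r_s^*\qquad(\gamma\in\Gamma,\ s\in\Lambda).
$$
The $\Gamma$-translates of $e(y)$ sum to $1$, so $\cH\cong\ell^2(\Gamma)\otimes e(y)\cH$, and $e(y)$ has finite rank $t$. Thus $\cC_0(y)$ is atomic, its atoms have finite rank, and they form finitely many free $\Gamma$-orbits.

The $\Gamma$-orbits of nonzero finite rank projections on $\cH$ form a separable metric space for the Hilbert--Schmidt distance. Its nonempty finite subsets form another such space for the Hausdorff distance, and $\Lambda$ acts on it isometrically. Sending $y$ to the set of orbits of atoms of $\cC_0(y)$ gives a $\Gamma$-invariant, $\Lambda$-equivariant map to this space.

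This map is measurable for $\cA^\Gamma\subset u(\Gamma)'=r(\Lambda)''$. The action of $\Lambda$ on $\cA^\Gamma$ preserves the trace and is weakly mixing, because $\Lambda$ is ICC. The distance between two independent values of the map is therefore almost surely constant. By separability, it is zero. Hence $\cC_0(y)$ is almost everywhere equal to one algebra $\mathcal D$, normalized by both groups.

The sum of a $\Gamma$-orbit of atoms of $\mathcal D$ is an element of $r(\Lambda)''$ with finite $\Lambda$-orbit, so it equals $1$. There is thus a single orbit, and
$$
\cH=\ell^2(\Gamma)\otimes\C^t,\qquad\mathcal D=\ell^\infty(\Gamma)\otimes1.
$$
The algebra $\mathcal D'\cap u(\Gamma)'=1\otimes M_t(\C)$ is a finite-dimensional subalgebra of $r(\Lambda)''$ normalized by $\Lambda$. Weak mixing forces $t=1$.

Now $\cH=L^2(L(\Gamma))$. A unit vector $w$ in an atom of $\mathcal D$ has orthonormal $\Gamma$-translates, so it is a unitary of $L(\Gamma)$. Since $r_s$ permutes the atoms, there are unique $\chi(s)\in\mathbb T$ and $\delta(s)\in\Gamma$ such that
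$$
w\theta(v_s)^*=\overline{\chi(s)}\,u_{\delta(s)}^*w.
$$
Equivalently, $\theta(v_s)=\chi(s)w^*u_{\delta(s)}w$. It follows that $\chi$ and $\delta$ are homomorphisms. The unitaries $\theta(v_s)$ form an orthonormal basis of $L^2(L(\Gamma))$, so $\delta$ is bijective.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first two assertions are immediate from Theorem~\ref{thm:main}. The theorem also shows that $\operatorname{Hom}(\Gamma,\mathbb T)\rtimes\Out(\Gamma)$ maps onto $\Out(L(\Gamma))$.

Suppose that $wu_\gamma w^*=\chi(\gamma)u_{\delta(\gamma)}$ for all $\gamma$. The absolute values of the Fourier coefficients of $w$ are constant on the sets $\{\delta(\gamma)g\gamma^{-1}:\gamma\in\Gamma\}$, so one of these sets is finite. Then $\delta$ agrees with $\Ad g$ on a finite index normal subgroup. That subgroup has trivial centralizer, so $\delta=\Ad g$. The ICC property now gives $w\in\mathbb Tu_g$ and $\chi=1$. This proves injectivity.
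\end{proof}

\end{document}
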